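\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\renewcommand{\d}{{\mathrm d}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{On the product $\log(1+1/m)\log(1+1/n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective lower bound, polynomial in the height, for linear
forms in $1$, $\log(1+1/m)$, $\log(1+1/n)$ and the product of these two
logarithms, whenever $m<n\le 3m/2$. In particular,
$\log(3/2)\log(4/3)$ is not a Liouville number.
\end{abstract}

\maketitle

\section{Introduction}
\label{s-intro}

In this paper we give effective lower bounds for linear forms involving
a product of two logarithms. The simplest case is the inequality
\begin{equation}\label{first}
\Bigl|c_0+c_1\log\frac32+c_2\log\frac43+c_3\log\frac32\,\log\frac43\Bigr|
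\ge C\,H^{-128},
\end{equation}
valid for all integers $c_0,\dots,c_3$ with $H:=\max|c_k|\ge1$, where
$C>0$ is effectively computable. Recall that the irrationality exponent
of an irrational real number $\xi$ is the supremum of those $\mu$ for
which $|\xi-a/b|<b^{-\mu}$ has infinitely many rational solutions, and
that $\xi$ is a Liouville number if this exponent is infinite.
By~\eqref{first}, the exponent of $\log(3/2)\log(4/3)$ is at most $129$.
We will prove a similar inequality for
\begin{equation}\label{four}
1,\quad \log\Bigl(1+\frac1m\Bigr),\quad \log\Bigl(1+\frac1n\Bigr),\quad
\log\Bigl(1+\frac1m\Bigr)\log\Bigl(1+\frac1n\Bigr),
\end{equation}
whenever $m$ and $n$ are positive integers with $m<n\le3m/2$.

Baker's theory~\cite{Ba} gives such bounds for linear forms in
logarithms. The corresponding bounds in higher degree belong to the
quantitative conjectures of Schanuel type~\cite{Wa}, and for products of
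independent logarithms they have been available only when the arguments
are close to~$1$. Galochkin~\cite{Ga} obtained results of this kind from
the theory of $G$-functions; see also~\cite{Ka} for recent Pad\'e
approximations to products. Hata~\cite{Ha} proved that $1$,
$\log(1+1/q)$, $\log(1-1/q)$ and $\log(1+1/q)\log(1-1/q)$ are linearly
independent over~$\mathbb Q$ for all integers $q\ge54$. Up to signs,
this is the case $(m,n)=(q-1,q)$ of~\eqref{four}. Calegari, Dimitrov and
Tang \cite[Theorem~C]{CDT} used arithmetic holonomy bounds to prove the
linear independence of~\eqref{four} when $0<|m/n-1|<10^{-6}$, and they
have since developed a quantitative form of their method~\cite{CDT2}.
Our theorem covers Hata's numbers for every $q\ge3$, and it replaces the
condition $|m/n-1|<10^{-6}$ by $m<n\le3m/2$.

On December 12, 2026, OpenAI announced a proof of Schanuel's conjecture,
accompanied by a formal verification (see \cite[Remark~1]{La}). That
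statement implies the transcendence of all the products considered here,
so we claim no priority for their irrationality. Schanuel's conjecture
does not say how small a nonzero polynomial in logarithms can be,
however, and it does not prevent such a product from being a Liouville
number. We are not aware of a quantitative version, and our argument
makes no use of the announced result.

Our proof compares the size of a determinant with its denominator.
Estimating determinants by means of capacities goes back to
P\'olya~\cite{Po}. Zudilin~\cite{Zu} turned it into an irrationality
criterion, which Brown~\cite{Br} extended to several variables, and
determinants estimated one prime at a time are central to the recent work
on $\zeta(5)$~\cite{Fa} and on Catalan's constant~\cite{OA}. Apart from
the prime number theorem, we will need only basic complex analysis and
linear algebra.

The argument rests on two observations. Let $\alpha_1$ and $\alpha_2$ be
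distinct positive rational numbers, both different from~$1$, and put
\begin{equation}\label{series}
\Lambda_k(t):=\log\frac{1-\alpha_kt}{1-t},
\qquad
M_k(x):=\log\frac{1-x/\alpha_k}{1-x}.
\end{equation}
These power series have rational coefficients, but their analytic
continuations satisfy $\Lambda_k(1/x)-M_k(x)=\log\alpha_k$. The first
observation is that, for a polynomial $\Phi\in\mathbb Z[X,Y]$, the series
\begin{equation}\label{kernel}
K(t,x):=\frac{\Phi\bigl(\Lambda_1(t)-M_1(x),\,\Lambda_2(t)-M_2(x)\bigr)}{1-tx}
=\sum_{i,j\ge0}k_{ij}\,t^ix^j
\end{equation}
therefore has rational coefficients, while its pole along $tx=1$ is
weighted by the single number $\Phi(\log\alpha_1,\log\alpha_2)$. When this
number is small the pole nearly cancels, and the minors of $(k_{ij})$ are
small. Kernels of this general shape are familiar from the theory of
integrable operators~\cite{IIKS}.

The second observation concerns the primes that occur in $\alpha_1$ and
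$\alpha_2$. Clearing denominators row by row and column by column is too
expensive. When $\Phi$ has degree at most one in each variable, however,
about half of that cost disappears from the determinant. We will see that
the remaining half can be paid for all $m<n\le3m/2$.

\section{Cancelling the pole and a zero estimate}
\label{sec2}

In this section we will separate the pole of $K(t,x)$ from its regular
part, and find a large minor of $(k_{ij})$ which is not zero. Write
$\alpha_k=a_k/b_k$ in lowest terms, and set
\[
D:=a_1b_1a_2b_2,\qquad \omega_k:=\log\alpha_k .
\]
Let $I=[u,v]$ be the smallest interval containing $1$, $\alpha_1$
and~$\alpha_2$. We fix a nonzero polynomial with integer coefficients,
\[
\Phi(X,Y)=c_0+c_1X+c_2Y+c_3XY,
\]
and put $H:=\max|c_k|$ and $\varepsilon:=\Phi(\omega_1,\omega_2)$.
Throughout the paper, the terms $O(\cdot)$ and $o(\cdot)$ are effective
and depend only on $\alpha_1$ and~$\alpha_2$, unless we say otherwise. The
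symbol $[t^i]$ denotes the coefficient of~$t^i$.

The functions
\begin{equation}\label{Lk}
L_k(z):=\int_1^{\alpha_k}\frac{\d s}{s-z}=\log\frac{z-\alpha_k}{z-1}
\end{equation}
are holomorphic on $\mathbb C\setminus I$ and vanish at infinity. For
small $t$ and $x$ we have
\begin{equation}\label{expansions}
\begin{aligned}
L_k(1/t)&=\Lambda_k(t)=\sum_{i\ge1}\frac{1-\alpha_k^{i}}{i}\,t^i,\\
L_k(x)-\omega_k&=M_k(x)=\sum_{j\ge1}\frac{1-\alpha_k^{-j}}{j}\,x^j.
\end{aligned}
\end{equation}
A polynomial $P(z)=\sum_i\pi_iz^i$ determines a linear combination of the
rows of $(k_{ij})$, with generating function
\[
h_P(x):=\sum_i\pi_i\sum_{j\ge0}k_{ij}x^j.
\]
Finally, let $\gamma_1:=c_1+c_3\omega_2$ and $\gamma_2:=c_2+c_3\omega_1$,
so that
\begin{equation}\label{translate}
\Phi(\omega_1+X,\omega_2+Y)=\varepsilon+\gamma_1X+\gamma_2Y+c_3XY.
\end{equation}

\begin{lemma}\label{split}
For $x$ near $0$, and any positively oriented simple contour $\Gamma$
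enclosing~$I$,
\begin{equation}\label{splitting}
h_P(x)=\varepsilon P(x)+g_P(x),\qquad
g_P(x):=\frac1{2\pi i}\oint_\Gamma P(z)G(z,x)\,\d z,
\end{equation}
where $G$ is the holomorphic function on $(\mathbb C\setminus I)^2$ given by
\begin{equation}\label{G}
\begin{split}
G(z,x)&:=\bigl(\gamma_1+c_3L_2(z)-c_3L_2(x)\bigr)
\int_1^{\alpha_1}\frac{\d s}{(s-z)(s-x)}\\
&\qquad+\gamma_2\int_1^{\alpha_2}\frac{\d s}{(s-z)(s-x)}.
\end{split}
\end{equation}
\end{lemma}

Before using the lemma, let us look at an example. If $\Phi=c_0+X$, then
$(k_{ij})$ is the Toeplitz matrix with $k_{ii}=c_0$ and
\[
k_{ij}=\frac{1-\alpha_1^{\,i-j}}{i-j}\qquad(i\ne j).
\]
Formula~\eqref{splitting} then says that
$k_{ij}=-\int_1^{\alpha_1}s^{i-j-1}\,\d s$, plus $\varepsilon$ on the
diagonal. Thus we obtain a perturbed matrix of moments. For $c_3\ne0$ the
Toeplitz structure is lost, and we cannot rely on positivity to prove that
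a determinant is nonzero. We use instead the classical Wronskian argument
from the Siegel--Shidlovskii theory~\cite{Sh}.

\begin{proposition}\label{zero}
For every $N>21$, the matrix
\[
(k_{ij}),\qquad 0\le i<N-21,\quad 0\le j<N,
\]
has rank $N-21$.
\end{proposition}

\begin{proof}
Suppose that $P\ne0$ and that $h_P$ vanishes to order at least $N$ at
$x=0$. We must show that $\deg P\ge N-21$.

Let $R_1$, $R_2$ and $R_3$ be the polynomial parts of the expansions of
$PL_1$, $PL_2$ and $PL_1L_2$ at infinity, and define
\begin{gather*}
F_0:=P,\qquad F_1:=R_1-PL_1,\qquad F_2:=R_2-PL_2,\\
F_3:=R_3-R_1L_2-R_2L_1+PL_1L_2.
\end{gather*}
Multiply \eqref{kernel} by $P(1/t)$ and take the constant term in~$t$.
With $z=1/t$, formulas \eqref{expansions} and \eqref{translate} give
\begin{equation}\label{cauchy}
h_P(x)=\frac1{2\pi i}\oint P(z)\,
\frac{\varepsilon+\gamma_1X+\gamma_2Y+c_3XY}{z-x}\,\d z,
\end{equation}
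where $X=L_1(z)-L_1(x)$, $Y=L_2(z)-L_2(x)$, and the contour is a large
circle. Integration against $\d z/(2\pi i(z-x))$ extracts polynomial
parts, so
\begin{equation}\label{combination}
h_P=\varepsilon F_0+\gamma_1F_1+\gamma_2F_2+c_3F_3.
\end{equation}
Since $\Phi\ne0$, the four coefficients are not all zero.

The $F_k$ continue analytically along all paths avoiding $1$, $\alpha_1$
and~$\alpha_2$. A closed path adds constants $\sigma_1$ and $\sigma_2$ to
$L_1$ and~$L_2$. It fixes $F_0$, and its effect on the other functions is
\begin{gather*}
F_1\mapsto F_1-\sigma_1F_0,\qquad F_2\mapsto F_2-\sigma_2F_0,\\
F_3\mapsto F_3-\sigma_1F_2-\sigma_2F_1+\sigma_1\sigma_2F_0.
\end{gather*}
The three singular points are distinct, so every pair
$(\sigma_1,\sigma_2)\in(2\pi i\mathbb Z)^2$ occurs. A linear relation
between the $F_k$ therefore gives a polynomial in $\sigma_1,\sigma_2$
which vanishes identically. Comparing the coefficients of
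$\sigma_1\sigma_2$, then of $\sigma_1$ and $\sigma_2$, and then the
constant term, we see that the relation is trivial. Hence the Wronskian
$W$ of $F_0,\dots,F_3$ is not zero. It is single-valued, because the
substitutions above are unipotent.

Near a singular point $s$, the $j$th derivative of each $F_k$ is bounded
by a constant times $|x-s|^{-j}\log^2|x-s|$. It follows that $W$ has a
pole of order at most $0+1+2+3=6$ at~$s$. The functions $F_1$, $F_2$ and
\[
F_3=(R_3-PL_1L_2)-F_1L_2-F_2L_1
\]
are holomorphic at infinity, so $W$ grows at most like $|x|^{\deg P}$.
Thus $W$ is a rational function with at most $\deg P+18$ zeros
in~$\mathbb C$. On the other hand, \eqref{combination} allows us to
replace one of the $F_k$ by $h_P$, which changes $W$ by a nonzero
constant factor. Therefore $W$ vanishes to order at least $N-3$ at the
origin, and $N-3\le\deg P+18$.
\end{proof}

\begin{proof}[Proof of Lemma~\textup{\ref{split}}]
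The term containing $\varepsilon$ in \eqref{cauchy} equals
$\varepsilon P(x)$. By~\eqref{Lk},
\[
\frac{L_k(z)-L_k(x)}{z-x}=\int_1^{\alpha_k}\frac{\d s}{(s-z)(s-x)},
\]
so the rest of the integrand is $P(z)G(z,x)$. This function has no
singularity at $z=x$, and we may shrink the contour to~$\Gamma$.
\end{proof}

For each $N>21$ we now choose a nonzero minor of order $N-21$ of the
matrix in Proposition~\ref{zero}, and call it $\Delta_N$. It is a rational
number.

\section{A double integral for the matrix entries}
\label{sec3}

Lemma~\ref{split} leads to a double integral around $I$, which we will
estimate with Chebyshev polynomials. Define
\begin{equation}\label{theta}
\varrho:=\frac{\sqrt v+\sqrt u}{\sqrt v-\sqrt u},\qquad
\theta:=\varrho+\sqrt{\varrho^2-1}.
\end{equation}

\begin{proposition}\label{upper}
If $|\varepsilon|\,\theta^{2N}\le H$, then
\[
\log|\Delta_N|\le-\frac{N^2}{2}\log\frac{16uv}{(v-u)^2}+N\log H+O(N\log N).
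\]
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Put
\[
A:=\frac{v-u}{4},\qquad B:=\frac{v-u}{4uv}.
\]
Let $P_i$ and $Q_j$ be the monic Chebyshev polynomials of degrees $i$
and $j$ for the intervals $[u,v]$ and $[1/v,1/u]$, respectively. Thus
$P_0=Q_0=1$, and for positive degrees
\[
P_i(z)=2A^i\,T_i\Bigl(\frac{2z-u-v}{v-u}\Bigr),\qquad
Q_j(w)=2B^j\,T_j\Bigl(\frac{2uvw-u-v}{v-u}\Bigr),
\]
where $T_i(\cos\phi)=\cos i\phi$.

Complete the matrix of Proposition~\ref{zero} to an $N\times N$ matrix
by adding $21$ rows. These are the unit vectors indexed by the columns
that do not occur in $\Delta_N$, so the new determinant is $\pm\Delta_N$.
Now combine the original rows according to the coefficients of the $P_i$,
and the columns according to the coefficients of the $Q_j$. Both
operations are unitriangular and preserve the determinant. For $i<N-21$,
the entry in position $(i,j)$ becomes
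\[
\Res_{x=0}\frac{h_{P_i}(x)Q_j(1/x)}{x}
=\varepsilon E_{ij}+\Res_{x=0}\frac{g_{P_i}(x)Q_j(1/x)}{x},
\]
where $E_{ij}$ is the constant term of $P_i(x)Q_j(1/x)$.

We estimate $E_{ij}$ on the circle $|x|=\sqrt{uv}$. All zeros of $P_i$
are positive, so on this circle
\[
|P_i(x)|\le|P_i(-\sqrt{uv})|\le2A^iT_i(\varrho)\le2(A\theta)^i.
\]
In the same way $|Q_j(1/x)|\le2(B\theta)^j$. Hence
\begin{equation}\label{E bound}
|\varepsilon E_{ij}|\le4|\varepsilon|\,\theta^{2N}A^iB^j\le4HA^iB^j.
\end{equation}

Next let $\Gamma$ be the curve at distance $N^{-2}$ from~$I$. It does not
enclose the origin. By~\eqref{G}, the function $g_{P_i}$ is holomorphic
on $\mathbb C\setminus I$ and vanishes at infinity. The residue theorem
gives
\begin{equation}\label{double}
\Res_{x=0}\frac{g_{P_i}(x)Q_j(1/x)}{x}
=\frac1{4\pi^2}\oint_\Gamma\oint_\Gamma
P_i(z)\,G(z,x)\,Q_j(1/x)\,\d z\,\frac{\d x}{x}.
\end{equation}
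If $w$ is within $O(N^{-2})$ of $[-1,1]$, then both numbers
$w\pm\sqrt{w^2-1}$ have modulus $1+O(1/N)$, so $T_i(w)=O(1)$ for
$i\le N$. Therefore $P_i(z)=O(A^i)$ and $Q_j(1/x)=O(B^j)$ on~$\Gamma$.
Formulas \eqref{Lk} and \eqref{G} show that $G(z,x)=O(HN^6)$ there.
Together with~\eqref{E bound}, this proves that the entry in position
$(i,j)$ is $O(HN^6A^iB^j)$.

The entries in the last $21$ rows are coefficients of the $Q_j$, and are
at most $(1+1/u)^N$ in absolute value. Divide the $i$th row by $A^i$ for
$i<N-21$, and the $j$th column by $B^j$ for $j<N$. Expanding the
determinant, we obtain
\[
|\Delta_N|\le(AB)^{N^2/2}\,N!\,(HN^6)^{N}e^{O(N)}.
\]
Since $AB=(v-u)^2/(16uv)$, the proposition follows.
\end{proof}

\section{The denominators}
\label{sec4}

We now turn to the arithmetic of $\Delta_N$. The primes which do not
divide $D$ enter only through the factors $1/i$ and $1/j$
in~\eqref{expansions}, while those dividing $D$ also enter through the
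powers of $\alpha_1$ and~$\alpha_2$. We treat the two cases in separate
lemmas. As usual, $v_p$ denotes the $p$-adic valuation.

\begin{lemma}\label{good}
We have
\[
\sum_{p\nmid D}v_p(\Delta_N)\log p\ge-\frac76N^2-o(N^2).
\]
\end{lemma}

\begin{proof}
Let $i,j<N$. By~\eqref{kernel}, $k_{ij}$ is an integer linear combination
of products of at most two coefficients of the series~\eqref{expansions}.
In each product, the indices belonging to $t$ add up to at most~$i$, and
those belonging to $x$ add up to at most~$j$.

If $p\nmid D$, then $v_p(k_{ij})\ge-2\log N/\log p$. Hence the primes
$p\le\sqrt N$ contribute at least $-O(N^{3/2}\log N)$ to the sum. If
$p>\sqrt N$, each coefficient in a product has valuation at least $-1$,
and its valuation can be negative only when its index is a positive
multiple of~$p$. Therefore
\[
v_p(k_{ij})\ge-\min\bigl(2,\ \lfloor i/p\rfloor+\lfloor j/p\rfloor\bigr).
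\]
Every term in the expansion of $\Delta_N$ uses each row and each column
at most once, so
\[
v_p(\Delta_N)\ge-\min\Bigl(2N,\ 2\sum_{i=0}^{N-1}\lfloor i/p\rfloor\Bigr).
\]
The inner sum equals $\sum_{l\ge1}\max(N-lp,0)$. Thus
$v_p(\Delta_N)\ge-N\psi(p/N)$, where
\[
\psi(s):=\begin{cases}
2&\text{for $0\le s\le1/3$},\\
4-6s&\text{for $1/3\le s\le1/2$},\\
2-2s&\text{for $1/2\le s\le1$},\\
0&\text{for $s\ge1$}.
\end{cases}
\]
By the prime number theorem,
\[
\sum_p\psi(p/N)\log p=N\int_0^1\psi(s)\,\d s+o(N)
=\Bigl(\frac23+\frac14+\frac14\Bigr)N+o(N).
\qedhere
\]
\end{proof}

\begin{lemma}\label{bad}
If $p\mid D$, then
\[
v_p(\Delta_N)\ge-\frac{N^2}{4}\,v_p(D)-O(N\log N).
\]
\end{lemma}

\begin{proof}
Put $\ell:=\log N/\log p$. Let $e\ge e'$ be the two numbers $v_p(b_1)$
and $v_p(b_2)$, and call the corresponding series $\Lambda$ and
$\Lambda'$. Let $f\ge f'$ be the two numbers $v_p(a_1)$ and $v_p(a_2)$,
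and call the corresponding series $M$ and $M'$. Then
$v_p(D)=e+e'+f+f'$. For $i,j<N$, formula~\eqref{expansions} gives
\[
v_p\bigl([t^i]\Lambda\bigr)\ge-ei-\ell,\qquad
v_p\bigl([x^j]M\bigr)\ge-fj-\ell,
\]
and the same inequalities hold for $\Lambda'$ and $M'$ with $e'$ and $f'$.

Since $\Phi$ has degree at most one in each variable, we can write
\[
K(t,x)=\sum_{\mu,\nu\in\{0,1\}}\Lambda(t)^\mu\,K_{\mu\nu}(t,x)\,M(x)^\nu,
\]
where $(1-tx)K_{\mu\nu}$ is a polynomial of degree at most two in
$\Lambda'(t)$ and $M'(x)$, with integer coefficients. Consequently, for
$r,s<N$,
\[
v_p\bigl([t^rx^s]K_{\mu\nu}\bigr)\ge-e'r-f's-2\ell.
\]
The identity
\[
k_{ij}=\sum_{\mu,r}\sum_{\nu,s}
\bigl([t^{i-r}]\Lambda^\mu\bigr)\bigl([t^rx^s]K_{\mu\nu}\bigr)
\bigl([x^{j-s}]M^\nu\bigr)
\]
expresses $(k_{ij})_{0\le i,j<N}$ as a product of three matrices, of
sizes $N\times2N$, $2N\times2N$ and $2N\times N$. Apply the Cauchy--Binet
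formula twice and expand the resulting minors. Then $\Delta_N$ becomes a
signed sum of products. In each of them, the rows $i$ of $\Delta_N$ are
matched with \emph{distinct} pairs $(\mu,r)$, the columns $j$ are matched
with distinct pairs $(\nu,s)$, and the chosen pairs of the two kinds are
matched with one another.

In a nonzero product we have $r\le i$, with equality when $\mu=0$. Apart
from multiples of $\ell$, the row $i$ therefore lowers the valuation by
at most
\[
e(i-r)+e'r=e'i+(e-e')(i-r).
\]
Suppose that exactly $d$ rows have $\mu=1$. Their indices $i$ are
distinct and less than~$N$, and the corresponding indices $r$ are
distinct and nonnegative. Hence the sum of $i-r$ over all rows is at most
$d(N-d)\le N^2/4$. The total contribution of the rows is thus at most
\[
e'\,\frac{N^2}{2}+(e-e')\frac{N^2}{4}=(e+e')\frac{N^2}{4}.
\]
By the same argument the columns contribute at most $(f+f')N^2/4$. The
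multiples of $\ell$ add up to at most $4N\ell$, and the lemma follows.
\end{proof}

Because $\Delta_N$ is a nonzero rational number, the two lemmas imply
\begin{equation}\label{lower}
\log|\Delta_N|=\sum_pv_p(\Delta_N)\log p
\ge-\Bigl(\frac76+\frac14\log D\Bigr)N^2-o(N^2).
\end{equation}
Notice that this bound is uniform in~$\Phi$. Comparing it with
Proposition~\ref{upper} gives a criterion for general $\alpha_1$
and~$\alpha_2$.

\begin{proposition}\label{criterion}
Suppose that
\begin{equation}\label{delta}
\delta:=\frac12\log\frac{16uv}{(v-u)^2}-\frac14\log D-\frac76>0,
\end{equation}
and let $\kappa>2\delta^{-1}\log\theta-1$, where $\theta$ is defined
in~\eqref{theta}. There is an effectively computable constant $C>0$,
depending only on $\alpha_1$, $\alpha_2$ and~$\kappa$, such that
\[
|c_0+c_1\log\alpha_1+c_2\log\alpha_2+c_3\log\alpha_1\log\alpha_2|
\ge C\,H^{-\kappa}
\]
for all integers $c_0,\dots,c_3$ with $H=\max|c_k|\ge1$.
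\end{proposition}

\begin{proof}
Choose $0<\delta'<\delta$ such that $2\log\theta\le(\kappa+1)\delta'$,
and take $N:=\lceil(\log H)/\delta'\rceil$. If
$|\varepsilon|\,\theta^{2N}\le H$, then Proposition~\ref{upper} and
\eqref{lower} give
\[
\delta N^2\le N\log H+o(N^2)\le\delta'N^2+o(N^2).
\]
This is impossible once $H\ge H_0$, where $H_0$ is an effectively
computable positive integer. For such $H$ we conclude that
\[
|\varepsilon|>H\theta^{-2N}\ge\theta^{-2}H^{1-2(\log\theta)/\delta'}
\ge\theta^{-2}H^{-\kappa}.
\]
We have not assumed that the $c_k$ are coprime. For an arbitrary $H\ge1$
we may therefore apply the last inequality to $H_0\Phi$. This proves the
proposition with $C=\theta^{-2}H_0^{-\kappa-1}$.
\end{proof}

\section{Specialization to $\alpha_1=1+1/m$ and $\alpha_2=1+1/n$}
\label{sec5}

It remains to evaluate the constants. Let $m<n$ be positive integers, and
take $\alpha_1=1+1/m$ and $\alpha_2=1+1/n$. Then $I=[1,1+1/m]$, and
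\[
\frac{16uv}{(v-u)^2}=16m(m+1),\qquad D=m(m+1)n(n+1).
\]
Formula~\eqref{delta} becomes
\begin{equation}\label{delta mn}
\delta=\log4-\frac76-\frac14\log\frac{n(n+1)}{m(m+1)},
\end{equation}
which is positive precisely when
\begin{equation}\label{window}
\frac{n(n+1)}{m(m+1)}<256\,e^{-14/3}=2.407\ldots\,.
\end{equation}
We also have
\begin{equation}\label{theta mn}
\varrho=2m+1+2\sqrt{m(m+1)},\qquad \theta<2\varrho<8m+4.
\end{equation}
If $n\le3m/2$, then the quotient in \eqref{window} is less than $9/4$, so
\begin{equation}\label{sixty}
\delta>\log4-\frac76-\frac12\log\frac32=0.0168\ldots>\frac1{60}.
\end{equation}
Here are the first few cases:
\begin{equation*}
\begin{tabular}{|c|c|c|c|}
\hline
$(m,n)$ & lower bound for $\delta$ & upper bound for $\theta$ & admissible $\kappa$\\
\hline
$(2,3)$ & $0.0463$ & $19.75$ & $128$\\
$(3,4)$ & $0.0919$ & $27.83$ & $72$\\
$(4,5)$ & $0.1182$ & $35.87$ & $60$\\
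$(4,6)$ & $0.0341$ & $35.87$ & $209$\\
\hline
\end{tabular}
\end{equation*}
The first line proves~\eqref{first}. Substituting \eqref{delta mn},
\eqref{theta mn} and \eqref{sixty} into Proposition~\ref{criterion}, we
obtain our result.

\begin{maintheorem}
Let $m<n$ be positive integers satisfying~\eqref{window}, and let
$\kappa=2\delta^{-1}\log(8m+4)-1$, with $\delta$ as in~\eqref{delta mn}.
There is an effectively computable $C=C(m,n)>0$ such that
\begin{multline*}
\Bigl|c_0+c_1\log\Bigl(1+\frac1m\Bigr)+c_2\log\Bigl(1+\frac1n\Bigr)\\
+c_3\log\Bigl(1+\frac1m\Bigr)\log\Bigl(1+\frac1n\Bigr)\Bigr|
\ge C\,H^{-\kappa}
\end{multline*}
for all integers $c_0,\dots,c_3$ with $H=\max|c_k|\ge1$. In particular,
the product of the two logarithms has irrationality exponent at most
$\kappa+1$. Condition~\eqref{window} holds whenever $m<n\le3m/2$, and in
that range one may take $\kappa=120\log(8m+4)$.
\end{maintheorem}

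Since $\log(1-1/q)=-\log(1+1/(q-1))$, the choice $(m,n)=(q-1,q)$ gives an
effective linear independence measure for Hata's four numbers for every
integer $q\ge3$.

\section{Conclusion}

Our method falls short of two cases which we would like to include. The
first is $q=2$, the only case of Hata's family left out by the main
theorem. It corresponds to $\log2\cdot\log(3/2)$, for which
\eqref{delta} gives $\delta=-0.055\ldots$\,. The second is
$\log2\cdot\log3$, the example singled out in \cite[\S\,14]{CDT}, for
which $\delta=-0.372\ldots$\,. We have not proved that either number has
a finite irrationality exponent. The estimate in Proposition~\ref{upper}
treats the two contours in~\eqref{double} independently, and it may be
possible to gain something by coupling them.

It would also be interesting to improve the dependence on $m$ and~$n$.
Our exponent grows like $\log m$, so in Hata's family the classical
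estimates~\cite{Ga} are stronger when $q$ is very large. The reason is
visible in~\eqref{delta mn}: the terms of size $\log m$ coming from the
capacity and from Lemma~\ref{bad} cancel exactly, and only the constant
$\log4-7/6$ remains. This is also why the ratio $n/m$ has to be bounded.
Products of logarithms of very different sizes seem to require a
different determinant.

\begin{thebibliography}{99}

\bibitem{Ba}
\textsc{A.~Baker},
\emph{Transcendental number theory}
(Cambridge University Press, Cambridge, 1975).

\bibitem{Br}
\textsc{F.~Brown},
Mellin transforms, transfinite diameter and rational approximations of integrals,
preprint \texttt{arXiv:\,2604.20741} (2026).

\bibitem{CDT}
\textsc{F.~Calegari}, \textsc{V.~Dimitrov}, and \textsc{Y.~Tang},
The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$,
preprint \texttt{arXiv:\,2408.15403} (2024).

\bibitem{CDT2}
\textsc{F.~Calegari}, \textsc{V.~Dimitrov}, and \textsc{Y.~Tang},
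Arithmetic holonomy bounds and effective Diophantine approximation,
preprint (2025).

\bibitem{Fa}
\textsc{Fauzan},
preprint on the irrationality of $\zeta(5)$ (2026).

\bibitem{Ga}
\textsc{A.\,I.~Galochkin},
Lower bounds of polynomials in the values of a certain class of analytic functions,
\emph{Mat. Sb. (N.S.)} \textbf{95(137)} (1974), 396--417.

\bibitem{Ha}
\textsc{M.~Hata},
The irrationality of $\log(1+1/q)\log(1-1/q)$,
\emph{Trans. Amer. Math. Soc.} \textbf{350} (1998), 2311--2327.

\bibitem{IIKS}
\textsc{A.\,R.~Its}, \textsc{A.\,G.~Izergin}, \textsc{V.\,E.~Korepin}, and \textsc{N.\,A.~Slavnov},
Differential equations for quantum correlation functions,
\emph{Internat. J. Modern Phys. B} \textbf{4} (1990), 1003--1037.

\bibitem{Ka}
\textsc{M.~Kawashima},
Pad\'e approximations for products of functions,
preprint \texttt{arXiv:\,2511.10057} (2025).

\bibitem{La}
\textsc{W.\,M.~Lawton},
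Joint distribution of leftmost digits in positional notation and Schanuel's conjecture,
preprint \texttt{arXiv:\,2603.03110} (2026).

\bibitem{OA}
\textsc{OpenAI},
Catalan's constant is irrational,
preprint, \url{https://github.com/openai/math} (2026).

\bibitem{Po}
\textsc{G.~P\'olya},
\"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe,
\emph{Math. Ann.} \textbf{99} (1928), 687--706.

\bibitem{Sh}
\textsc{A.\,B.~Shidlovskii},
\emph{Transcendental numbers}
(de Gruyter, Berlin, 1989).

\bibitem{Wa}
\textsc{M.~Waldschmidt},
Open Diophantine problems,
\emph{Mosc. Math. J.} \textbf{4} (2004), no.~1, 245--305.

\bibitem{Zu}
\textsc{W.~Zudilin},
A determinantal approach to irrationality,
\emph{Constr. Approx.} \textbf{45} (2017), 301--310.

\end{thebibliography}
\end{document}
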